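\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Chow}{\mathrm{Chow}(\bbC)_\bbQ}
\newcommand{\DM}{\mathrm{DM}_{\mathrm{gm}}(\bbC)_\bbQ}
\DeclareMathOperator{\CH}{CH}
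\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Linear sections and the Lefschetz theorems]{Linear sections and the Lefschetz theorems for arbitrary Weil cohomologies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assume the standard conjecture of Lefschetz type for singular cohomology. We prove that every tensor functor from complex Chow motives to super vector spaces carries a canonical filtration, whose associated graded is a Weil cohomology satisfying the weak and the hard Lefschetz theorems. In particular, weak Lefschetz implies hard Lefschetz for every Weil cohomology. The Betti numbers of these theories are bounded below by the classical ones. As an application, under the same assumption, all mixed motives are Schur-finite, and the Kimura-finiteness of a variety is equivalent to a single Betti number being independent of the theory.
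\end{abstract}

\maketitle

\section{Introduction and statement of results}

An object of a $\bbQ$-linear, idempotent complete, symmetric monoidal category is {\em Schur-finite} if some Schur functor kills it \cite{Deligne}. It is {\em Kimura-finite} if it is the sum of an object killed by an exterior power and an object killed by a symmetric power \cite{Kimura}. The first property is expected of all objects of Voevodsky's category $\DM$, and the second of all objects of the category of Chow motives $\Chow$.

Linear sections are central to these conjectures. Ayoub \cite[Prop.~5.7]{Ayoub} reduced the first one to hypersurfaces. Tabuada \cite{Tabuada} proved both for certain linear sections of Grassmannians, spinor varieties, and determinantal varieties, by reducing them to curves and points through homological projective duality. The motive of a general linear section does not come from curves. What controls its singular cohomology is the pair of Lefschetz theorems, whose classical proofs use Morse theory and Hodge theory and do not apply to other realizations of motives.

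Let us call {\em fibre functor} any $\bbQ$-linear symmetric monoidal functor $\omega$ from $\Chow$ to the finite dimensional super vector spaces over a field of characteristic zero. We write $\omega(X)$ for $\omega(\fh(X))$. Weil cohomologies are fibre functors, and so is periodic cyclic homology. No $\bbZ$-grading and no vanishing property is required.

\smallskip
{\it Question: Do the Lefschetz theorems hold for every fibre functor?}
\smallskip

Let $X$ be a smooth connected projective variety of dimension $n$. An ample class $L$ acts nilpotently on $\omega(X)$. Choose a Jordan basis, and in a block $x,Lx,\ldots,L^{s-1}x$ of size $s$ give $L^ax$ the degree $n-s+1+2a$. Let $F^j\omega(X)$ be the span of the basis vectors of degree $\geq j$. This filtration does not depend on the basis.

A Weil cohomology $H^\ast$ satisfies {\em weak Lefschetz} if, for every smooth very ample divisor $Y\subset X$, the map $H^j(X)\to H^j(Y)$ is bijective for $j\leq n-2$ and injective for $j=n-1$. It satisfies {\em hard Lefschetz} if $L^j\colon H^{n-j}(X)\to H^{n+j}(X)$ is always bijective. If both hold, we call it a {\em Lefschetz cohomology}.

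We denote by {\em Conjecture B} Grothendieck's standard conjecture of Lefschetz type for the {\em singular} cohomology of all smooth projective complex varieties: the inverses of the maps $L^j$ are induced by algebraic cycles \cite{Kleiman}. It is a special case of the Hodge conjecture. We write $b_j(X)$ for the classical Betti numbers.

\begin{theorem}[Lefschetz theorems]\label{thm:main}
Assume Conjecture B, and let $\omega$ be any fibre functor.
\begin{itemize}
\item[(i)] The filtration $F^\bullet\omega(X)$ is independent of $L$ and compatible with products. Correspondences of degree $r$ send $F^j$ to $F^{j+2r}$, and $\gr^j_F\omega(X)$ has parity $j$.
\item[(ii)] The functor $H^\ast:=\gr^\ast_F\omega$ is a Lefschetz cohomology.
\item[(iii)] For $n\geq1$, the integers $e_j:=\dim H^j(X)-b_j(X)$ satisfy
$$0=e_0\leq e_1\leq\cdots\leq e_n\leq 2e_{n-1}\,.$$
\end{itemize}
\end{theorem}

Thus a statement about cycles modulo homological equivalence, in one cohomology theory, forces the Lefschetz theorems on all realizations of Chow motives. Moreover, singular cohomology is the smallest of them.

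\begin{corollary}\label{cor:hard}
Assume Conjecture B. Every Weil cohomology on smooth projective complex varieties which satisfies weak Lefschetz also satisfies hard Lefschetz.
\end{corollary}

\subsection*{The vanishing part of a linear section}
Theorem \ref{thm:main} rests on a rational equivalence. For a smooth equidimensional variety $Z$, consider the cycle
$$a_k(Z):=\frac{1}{k!}\sum_{\sigma\in\fS_k}\sgn(\sigma)^{\dim Z+1}\,[\text{graph of }\sigma]\in\CH^\ast(Z^k\times Z^k)_\bbQ\,.$$
When $Z$ is projective, it is the projector onto $\wedge^k\fh(Z)$ if $\dim Z$ is even, and onto $\Sym^k\fh(Z)$ if $\dim Z$ is odd. A superscript $(l)$ will indicate that a morphism is applied to the $l^{\mathrm{th}}$ factor of a tensor product.

\begin{theorem}\label{thm:relation}
Assume Conjecture B. Let $i\colon Y\to X$ be a smooth very ample divisor, and let $\nu:=b_{n-1}(Y)-b_{n-1}(X)$. For every $k>\nu$ there exist correspondences $R_1,\ldots,R_k$ such that, modulo rational equivalence,
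\begin{equation}\label{eq:relation}
a_k(Y)=\sum_{l=1}^k R_l\circ i_\ast^{(l)}\,.
\end{equation}
\end{theorem}

In other words, the kernel of the Gysin morphism satisfies Kimura's relation, with the optimal exponent. Nothing is assumed about the motive of $X$.

\subsection*{Schur-finiteness and Kimura-finiteness}
The preceding results have the following consequences for the two finiteness conjectures.

\begin{theorem}\label{thm:finite}
Assume Conjecture B.
\begin{itemize}
\item[(i)] Every object of $\DM$ is Schur-finite.
\item[(ii)] A Chow motive killed by all Lefschetz cohomologies is zero.
\item[(iii)] Let $X$ be a smooth connected projective variety of dimension $n\geq1$. Then $\fh(X)$ is Kimura-finite if and only if $\dim H^{n-1}(X)=b_{n-1}(X)$ for every Lefschetz cohomology $H^\ast$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:examples}
Assume Conjecture B. The following have Kimura-finite motives:
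\begin{itemize}
\item[(i)] smooth linear sections, of the expected dimension, of a smooth projective variety with Kimura-finite motive, in any projective embedding;
\item[(ii)] smooth projective surfaces on which some ample class is a $\bbQ$-linear combination of rational curves.
\end{itemize}
\end{corollary}

Item (i) covers the Grassmannians and the spinor variety of \cite{Tabuada} in all codimensions. Item (ii) covers all projective K3 surfaces, by the Bogomolov--Mumford theorem; see \cite[\S1]{LL}.

\begin{remark}
\begin{itemize}
\item[(i)] All these results are conditional on Conjecture B. Even under this assumption, we do not prove Kimura's conjecture in general. By Theorem \ref{thm:finite}(iii), what is missing is exactly the inequality $e_{n-1}\leq0$.
\item[(ii)] In the axiomatic theory, the two Lefschetz theorems are imposed as hypotheses; see \cite{Kleiman,BVK}. Over a finite field, Katz and Messing \cite{KM} deduced hard Lefschetz and the classical Betti numbers from weak Lefschetz. They used Frobenius and Deligne's theorems, which have no counterpart here. We know of no earlier version of Theorem \ref{thm:main}. For recent unconditional results on the finiteness of motives of surfaces, which we do not use, see \cite{FF,OpenAI}.
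\item[(iii)] Obtaining rational equivalences from Conjecture B, by spreading cycles over a linear system, is an idea of Voisin \cite{Voisin}. The stratification in Lemma \ref{lem:spread} is in the style of Fu, Laterveer, and Vial \cite{FLV}. Determinants of eigenspaces of cyclic covers were studied, for curves, by Schoen \cite{Schoen}. Lemma \ref{lem:points} adapts an argument of Deligne \cite[\S2]{Deligne}; see O'Sullivan \cite{OSullivan} for more general results.
\end{itemize}
\end{remark}

\section{Preliminaries}
From now on we assume Conjecture B. It implies that the K\"unneth projectors of singular cohomology $H^\ast_B$ are algebraic \cite{Kleiman}. Chow groups have rational coefficients unless stated otherwise.

\subsection{Chow motives and fibre functors}
We use the contravariant conventions of \cite[\S4]{Andre}. A correspondence of degree $r$ from $X$ to $X'$ is an element of $\CH^{\dim X+r}(X\times X')$. For a correspondence between products, the factors of the source are called {\em inputs} and those of the target {\em outputs}. A Weil cohomology amounts to a tensor functor from $\Chow$ to finite dimensional $\bbZ$-graded vector spaces, with the Koszul sign rule, which sends varieties to degrees $\geq0$ and the Lefschetz motive to degree $2$.

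A fibre functor $\omega$ sends the Lefschetz motive to an even line, which we trivialize. All correspondences then act by even maps. The space $\omega(X)$ has a perfect Poincar\'e pairing, for which push-forward is adjoint to pull-back. The superdimension of $\omega(M)$ is the trace of $\id_M$, so it does not depend on $\omega$. Algebraically trivial cycles are $\otimes$-nilpotent \cite{Nilpotence}, so $\omega$ kills them.

\subsection{The filtration}\label{sub:filtration}
Up to reindexing, $F^\bullet$ is the monodromy filtration of the nilpotent operator $L$. By \cite[1.6.9]{WeilII}, it is compatible with tensor products and duals. Hence the filtration on $\omega(X\times X')$ defined by $L+L'$ is the tensor product filtration, and the orthogonal of $F^j\omega(X)$ is $F^{2n-j+1}\omega(X)$.

\subsection{Cycles in families}
We use the specialization maps of \cite[\S20.3]{Fulton}. For smooth schemes over a discrete valuation ring, they commute with pull-backs, products, and proper push-forwards. On smooth projective families they therefore respect compositions, tensor products, and partial traces of correspondences.

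\begin{lemma}\label{lem:transport}
Let $p\colon\cZ\to T$ be a smooth projective morphism to a smooth connected variety, and let $\xi$ be a global section of $R^{2r}p_\ast\bbC$. If $\xi$ is a $\bbC$-linear combination of algebraic classes on one fibre, then some element of $\CH^r(\cZ)_\bbC$ has class $\xi$ on every fibre.
\end{lemma}
\begin{proof}
The invariant classes and the algebraic classes form subspaces defined over $\bbQ$, so we may assume that $\xi$ is rational. By Andr\'e's deformation principle \cite[Thm.~0.5]{Motivated}, a global section which is motivated on one fibre is motivated on all fibres. Under Conjecture B, motivated classes are algebraic. Since the relative Hilbert scheme has countably many components, $\xi$ is represented by a relative cycle over a finite \'etale cover of a dense open subset of $T$. Push this cycle forward, divide by the degree, and take the closure. The fibre classes of the result form a flat section, which agrees with $\xi$.
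\end{proof}

\section{Proof of Theorem \ref{thm:main}}
We admit Theorem \ref{thm:relation}, whose proof in \S\ref{sec:relation} is independent of this section. Replacing $L$ by a multiple does not change $F^\bullet$, so we take $L$ very ample. Let $n\geq1$, let $i\colon Y\to X$ be a smooth member of $|L|$, and put $U:=X\smallsetminus Y$. We first specialize \eqref{eq:relation} to singular divisors.

\begin{proposition}\label{prop:degenerate}
The following holds for $k\gg0$.
\begin{itemize}
\item[(i)] Let $D^\circ$ be the smooth locus of any $D\in|L|$. The image of $a_k(D^\circ)$ in $X^k\times(D^\circ)^k$, which is a combination of graphs, is rationally equivalent to a sum $\sum_l L^{(l)}\cdot R'_l$, where $L^{(l)}$ is pulled back from the $l^{\mathrm{th}}$ factor of $X^k$.
\item[(ii)] We have $a_k(U)=0$ in $\CH^\ast(U^k\times U^k)$.
\end{itemize}
\end{proposition}
\begin{proof}
Take a general pencil through $D$. Since $\overline{\bbC(t)}\simeq\bbC$, a relation \eqref{eq:relation} holds for its geometric generic member. Taking a trace, we obtain one for its generic member. Precomposition with $(i^\ast)^{\otimes k}$ gives $a_k\circ(i^\ast)^{\otimes k}=\sum_lR'_l\circ L^{(l)}$. Specializing this identity on the smooth locus of the pencil yields (i).

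As a cycle, $R_l\circ i^{(l)}_\ast$ is the pull-back of $R_l$ along $i$ in the $l^{\mathrm{th}}$ input. Hence \eqref{eq:relation} itself specializes to an identity
\begin{equation}\label{eq:open}
a_k(D^\circ)=\sum_l(i^{(l)})^\ast R_l\,,
\end{equation}
where $R_l$ lives on the product in which the $l^{\mathrm{th}}$ input is the ambient variety.

Apply this to the ambient variety $X\times\bbP^1$ and to $D=Y\times\bbP^1+X\times\{0,\infty\}$. For $\epsilon\in\{0,\infty\}^k$, embed $U^k\times U^k$ in $(D^\circ)^k\times(D^\circ)^k$ by placing the $l^{\mathrm{th}}$ input in $U\times\{\epsilon_l\}$ and all outputs in $U\times\{0\}$. Restrict \eqref{eq:open} along these embeddings and take the alternating sum over $\epsilon$. The restriction of the $l^{\mathrm{th}}$ term on the right does not depend on $\epsilon_l$, so the right side gives zero. On the left only $\epsilon=(0,\ldots,0)$ contributes, and it gives $a_k(U)$.
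\end{proof}

Let $(X',L',i'\colon Y'\to X')$ be a second such triple, with $\dim X'=n'$. We allow $X'$ to be a point, with $Y'$ empty.

\begin{lemma}\label{lem:parity}
\begin{itemize}
\item[(i)] If $\xi\in\omega(X)\otimes\omega(X')$ has parity $n+n'$ and is killed by $L+L'$, then its image in $\omega(Y)\otimes\coker(i'_\ast)$ is zero.
\item[(ii)] If $x\in\omega(X)$ has parity $n+1$ and $i^\ast x=0$, then $x\in\im(i_\ast)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Apply Proposition \ref{prop:degenerate}(i) to $D=Y\times X'+X\times Y'$ in $X\times X'$, and restrict the outputs to $Y\times(X'\smallsetminus Y')$. By the localization sequence, the correspondence $a_k(Y\times X')\circ(i^\ast\otimes\id)^{\otimes k}$ is a sum of terms of two kinds. Those of the first kind factor through $L+L'$ on some input, so they kill $\xi^{\otimes k}$. Those of the second kind factor through $\id\otimes i'_\ast$ on some output. By its parity, $\xi^{\otimes k}$ is fixed by the signed average defining $a_k(Y\times X')$. Hence the image $\overline\xi$ of $\xi$ satisfies $\overline\xi{}^{\otimes k}=0$, and so $\overline\xi=0$.

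(ii) By Proposition \ref{prop:degenerate}(ii), $a_k(X)$ is a sum of terms which factor either through $i^\ast$ on some input or through $i_\ast$ on some output. Since $a_k(X)$ fixes $x^{\otimes k}$, the image of $x^{\otimes k}$ in $\coker(i_\ast)^{\otimes k}$ is zero.
\end{proof}

\begin{proposition}\label{prop:jordan}
\begin{itemize}
\item[(i)] On $\omega(X)$ we have $\ker(L)=\ker(i^\ast)$ and $\im(L)=\im(i_\ast)$.
\item[(ii)] There is an $L$-equivariant isomorphism $\omega(Y)\simeq\omega(X)/\ker(L)\oplus\ker(i_\ast)$, given by $i^\ast$ on the first summand, and $L$ kills the second summand.
\item[(iii)] Every Jordan block of $L$ of size $s$ in $\omega(X)$ has parity $n+s-1$.
\end{itemize}
\end{proposition}
\begin{proof}
We use induction on $n$, item (iii) being clear in dimension zero. Recall that $i_\ast i^\ast=L$ on $X$ and $i^\ast i_\ast=L$ on $Y$.

Suppose that $x$ is homogeneous, with $Lx=0$ and $i^\ast x\neq0$. Lemma \ref{lem:parity}(i), with $X'$ a point, shows that $x$ has parity $n-1$. With $X'=X$ and $\xi=x\otimes x$, it shows that $x=i_\ast y$ for some $y$ of parity $n-1$. We have $L^2y=i^\ast Lx=0$.

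By induction, $\omega(Y)$ has no block of size $2$ and parity $n-1$. Hence $y=Ly_1+y_2$, with $Ly_2=0$ and with $y_1,y_2$ of parity $n-1$. Put $x_1:=i_\ast y_1$. Since $i^\ast i_\ast y_2=0$, we have $i^\ast Lx_1=i^\ast x\neq0$ and $L^2x_1=0$. The element
$$\xi:=Lx_1\otimes1-x_1\otimes[\mathrm{pt}]\in\omega(X)\otimes\omega(\bbP^1)$$
has parity $n+1$ and is killed by $L+[\mathrm{pt}]$. Its image in $\omega(Y)\otimes\coker(i'_\ast)$ is $i^\ast x\otimes1\neq0$, contradicting Lemma \ref{lem:parity}(i). So $\ker(L)=\ker(i^\ast)$. Taking orthogonals gives $\im(L)=\im(i_\ast)$.

These two equalities give $\omega(Y)=\im(i^\ast)\oplus\ker(i_\ast)$, whence (ii). By (ii), a block of size $s\geq2$ in $\omega(X)$ yields a block of size $s-1$, of the same parity, in $\omega(Y)$. So (iii) holds for it by induction. A block of size $1$ lies in $\ker(L)=\ker(i^\ast)$ and not in $\im(L)=\im(i_\ast)$. It has parity $n$ by Lemma \ref{lem:parity}(ii).
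\end{proof}

Let $X=X_n\supset X_{n-1}\supset\cdots\supset X_{n-s}$ be smooth, each being cut out in the previous one by a section of a positive multiple of $L$. Applying Proposition \ref{prop:jordan}(i) $s$ times, we obtain, for $x\in\omega(X)$,
\begin{equation}\label{eq:restriction}
L^sx=0\quad\Longrightarrow\quad x|_{X_{n-s}}=0\,.
\end{equation}
This proves Corollary \ref{cor:hard}. Indeed, if $\omega=H^\ast$ satisfies weak Lefschetz, then $H^{n-s}(X)$ injects into $H^{n-s}(X_{n-s})$. So $L^s$ is injective on $H^{n-s}(X)$, and it is bijective by Poincar\'e duality.

\begin{proposition}\label{prop:cycles}
The class of any $z\in\CH^p(X)$ belongs to $F^{2p}\omega(X)$.
\end{proposition}
\begin{proof}
By \S\ref{sub:filtration}, we must show that $z$ is orthogonal to $L^ax$ whenever $s\geq1$, $L^sx=0$, and $n-s+1+2a>2(n-p)$. The cycle $L^az$ has dimension $q:=n-p-a$, and the inequality reads $2q\leq n-s$. We may assume that $q\geq0$.

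We use two classical facts about a smooth projective variety of dimension greater than $2q$. Its cycles of dimension $q$ are, with rational coefficients, rationally equivalent to combinations of smooth subvarieties \cite{Smoothing,KV}. Each smooth subvariety of dimension $q$ lies in a smooth hypersurface section of large degree \cite{AK}.

So we may replace $L^az$ by a smooth subvariety $Z$, and find a chain as above with $Z\subset X_{n-s}$. By \eqref{eq:restriction}, $x|_Z=0$.
\end{proof}

We can now prove item (i) of Theorem \ref{thm:main}. By Proposition \ref{prop:cycles}, a correspondence of degree $r$ from $(X,L)$ to $(X',L')$ lies in $F^{2n+2r}\omega(X\times X')$. By \S\ref{sub:filtration}, it sends $F^j$ to $F^{j+2r}$. Applied to the diagonal, with two different ample classes on $X$, this shows that $F^\bullet$ is independent of $L$. The assertion on parity is Proposition \ref{prop:jordan}(iii).

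It follows that $H^\ast=\gr_F^\ast\omega$ defines a tensor functor to graded vector spaces with the Koszul sign rule. Since $L^{n+1}=0$, the space $H^\ast(X)$ lies in degrees $0,\ldots,2n$. Hard Lefschetz holds by construction. Weak Lefschetz follows from Proposition \ref{prop:jordan}(ii), because $\ker(L)$ contributes to $H^\ast(X)$ only in degrees $\geq n$, and $\ker(i_\ast)$ contributes to $H^\ast(Y)$ only in degree $n-1$. This proves item (ii).

Finally, we prove item (iii). The operator $L^n$ is induced by a zero-cycle of nonzero degree on $X\times X$, so it has rank one. Hence $e_0=0$. Put $s_j:=e_j-e_{j-1}+\cdots\pm e_0$ and $s_{-1}:=0$, and choose a complete chain $X_n\supset\cdots\supset X_0$ as above. The Euler characteristic of $X_r$ is the classical one. Weak Lefschetz and Poincar\'e duality therefore give
\begin{equation}\label{eq:middle}
\dim H^r(X_r)-b_r(X_r)=2s_{r-1}\,.
\end{equation}
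For $r<n$, the kernel of $\omega(X_r)\to\omega(X_{r+1})$ has parity $r$ and dimension $\dim H^r(X_r)-\dim H^r(X)$. Theorem \ref{thm:relation} shows that its ordinary $k^{\mathrm{th}}$ exterior power vanishes for $k>b_r(X_r)-b_r(X)$. By \eqref{eq:middle}, this means that $2s_{r-1}\leq e_r$, that is, $s_{r-1}\leq s_r$. Since $e_j=s_j+s_{j-1}$ and $e_n=2s_{n-1}$, item (iii) follows.

\section{Proof of Theorem \ref{thm:relation}}\label{sec:relation}
If $n=1$, then $\fh(Y)$ is a sum of $\nu+1$ copies of the unit, and the claim is linear algebra. So let $n\geq2$; then $Y$ is connected. Since \eqref{eq:relation} is a linear equation in the $R_l$, it suffices to solve it with complex coefficients, which we use throughout this section. Fix $k>\nu$, and put $L:=\cO_X(Y)$ and $N:=n+1$.

We will construct a family of cyclic covers of dimension $N$, and a cycle representing the determinant of an eigenspace of their cohomology. We then compute a partial trace of this cycle in two ways: on the whole family, and on a special fibre whose motive contains $\fh(Y)(-1)$.

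\subsection{A family of cyclic covers}
Embed $X$ by $|L|$, and let $\pi\colon P\to C$ be the blow-up of the projective cone $C$ over $X$ at its vertex $o$. The variety $P$ is smooth of dimension $N$. We identify the exceptional divisor with $X$; its normal bundle is $L^{-1}$.

Let $\Gamma$ be the vector space of forms of degree $d\geq2k$ on the ambient projective space of $C$. For $g\in\Gamma$, let $D_g\subset P$ be its zero scheme. Fix $f\in\Gamma$ with $f(o)\neq0$ and $D_f$ smooth. Let $\Gamma^\circ$ be the dense open set of those $g$ for which $g(o)\neq0$ and $D_g$ is a smooth divisor transversal to $D_f$. Given an odd prime $m$, put
$$\cW:=\{(g,x,[z_0:z_1])\in\Gamma\times P\times\bbP^1\mid z_0^m\,g(x)=z_1^m\,f(x)\}\,,\qquad z:=z_1/z_0\,.$$
For $g\in\Gamma^\circ$, the fibre $W_g$ is smooth, connected, and of dimension $N$. Let $\zeta$ be a primitive $m^{\mathrm{th}}$ root of unity and $\sigma$ the automorphism $z\mapsto\zeta z$. Let $\fm$ be the relative Chow motive over $\Gamma^\circ$ on which $\sigma^\ast=\zeta$.

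Let $\cW^\times\subset\cW$ be the open set where $f\neq0$ and $z\neq0,\infty$. Its complement is stable under the scaling of $z$ by the whole multiplicative group $\bbG_{\mathrm m}$. Hence
$$H^\ast_B(\fm_g)=H^\ast_c(U_g,\cL)\,,$$
where $U_g:=P\smallsetminus(D_f\cup D_g)$ and $\cL$ is a local system of rank one which is trivial on $X$.

The preimage of $X$ in $W_g$ consists of $m$ disjoint copies of $X$, each with normal bundle $L^{-1}$. Let $\res$ be the restriction to this preimage, and set
$$V_g:=\ker(\res)\cap H^N_B(\fm_g)\,,\qquad b:=\dim V_g\,.$$

\begin{lemma}\label{lem:choice}
We can choose $d$ and $m$ such that $k\leq b<m$.
\end{lemma}
\begin{proof}
Let $b_\ast$ be the total Betti number of $X$. The map $\pi$ sends $U_g$ properly onto an affine variety of dimension $N$, and contracts only $X$. Artin vanishing and the Leray spectral sequence give $\dim H^j(U_g,\cL^{\pm1})\leq b_j(X)$ for $j>N$. By Poincar\'e duality on $U_g$ and on $W_g$, the cohomology of $\fm_g$ outside degree $N$ has dimension at most $2b_\ast$. Hence $b\geq|\chi(U_g)|-3b_\ast$.

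We have $\chi(U_g)=\int_Pc(T_P)(1+d\eta)^{-2}$, where $\eta$ is the pull-back of the hyperplane class. Since $\eta^N>0$, this is a polynomial of degree $N$ in $d$. So we can fix $d$ such that $b\geq k$ for all $m$. The space $U_g$ does not depend on $m$ and has the homotopy type of a finite complex. Thus $b$ is bounded independently of $m$, and we take $m$ larger than this bound.
\end{proof}

\subsection{The determinant cycle}
Let $\res^t$ be the Gysin map from the preimage of $X$. We have $\res\circ\res^t=-L$. Let $\Lambda$ be the inverse of $L\colon H_B^{n-1}\to H_B^{n+1}$ on this preimage. Then $\id+\res^t\circ\Lambda\circ\res$ projects $H^N_B(\fm_g)$ onto $V_g$.

We thus obtain a projector $p_g$ of $H_B^\ast(W_g)$ onto $V_g$ which is flat in $g$, and which is algebraic by Conjecture B. The same holds for the projector
$$\Pi_g:=a_b(W_g)\circ p_g^{\otimes b}$$
of $H_B^\ast(W_g^b)$ onto the line $\det V_g$.

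By \cite[4.2.8]{HodgeII}, the determinant of a complex local subsystem of the cohomology of a smooth projective family has finite monodromy. Let $\widetilde\Gamma\to\Gamma^\circ$ be the connected cyclic \'etale cover which trivializes $\det V$, with Galois group $G$. Fix a point of $\widetilde\Gamma$, lying over $g_1\in\Gamma^\circ$. Parallel transport of $\det V$, combined with the projectors $\Pi$, gives flat families of maps
$$H_B^\ast(W_{g_1}^b)\to H_B^\ast(W_g^b)\qquad\text{and}\qquad H_B^\ast(W_g^b)\to H_B^\ast(W_{g_1}^b)$$
over $\widetilde\Gamma$. At the base point both are equal to $\Pi_{g_1}$. The group $G$ acts on them through two mutually inverse characters.

By Lemma \ref{lem:transport}, they are induced by morphisms of relative Chow motives
$$\alpha\colon\fh(W_{g_1})^{\otimes b}\to\fm^{\otimes b}\,,\qquad\beta\colon\fm^{\otimes b}\to\fh(W_{g_1})^{\otimes b}$$
over $\widetilde\Gamma$. After projecting onto eigenspaces, we may assume that $G$ acts on the Chow classes $\alpha$ and $\beta$ through the same two characters. Then $\alpha\circ\beta$ descends to $\Gamma^\circ$, and its class on each fibre is $\Pi_g$.

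Let $Q$ be the endomorphism of $\fm^{\otimes k}$ obtained by taking the partial trace of $\alpha\circ\beta$ over the last $b-k$ factors, and precomposing with $a_k$. On $\wedge^kV_g$ it acts by the nonzero scalar $c=\pm\binom{b}{k}^{-1}$.

\begin{lemma}\label{lem:spread}
There are relative correspondences $R_l$ over $\Gamma^\circ$ such that, on $\fm^{\otimes k}$,
\begin{equation}\label{eq:Q}
Q=c\,a_k+\sum_{l=1}^kR_l\circ\res^{(l)}\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\cW^{2k}$ be the fibre power over $\Gamma$. Extend $Q$ to a class of dimension $kN+\dim\Gamma$ on $\cW^{2k}$. We may take it in the eigenspace of a character $\psi$ of $\mu_m^{2k}$, which is one faithful character on each input and the inverse character on each output. We compute this eigenspace with the localization sequence.

On the closed subset where the $l^{\mathrm{th}}$ coordinate is outside $\cW^\times$, the action of the $l^{\mathrm{th}}$ factor $\mu_m$ extends to $\bbG_{\mathrm m}$. So it is trivial on Chow groups, and this subset does not contribute. Cycles supported where the $l^{\mathrm{th}}$ input lies over $X\subset P$ give terms $R_l\circ\res^{(l)}$.

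Remove all these closed subsets. Write the remaining points as $(g,(x_l,z_l)_l)$, and partition the $2k$ indices into blocks according to the value of $\pi(x_l)$. Stratify by this partition, and by the block, if any, which lies over $o$.

Forms of degree $d$ take arbitrary values at $2k$ or fewer distinct points. Hence each stratum is an affine bundle over its image in $(P\times\bbG_{\mathrm m})^{2k}$, and in this image the only condition on the $z_l$ is that $z_l^m$ be constant on each block. The diagonal subgroup $\mu_m$ of a block therefore acts on the image through an action of $\bbG_{\mathrm m}$. So it acts trivially on the Chow groups of the stratum.

Since $k<m$, a stratum can thus contribute to the $\psi$-eigenspace only if each block has as many inputs as outputs. No input lies over $o$, so there is then no block over $o$. If there are $q$ blocks, then $q\leq k$ and the stratum has dimension $qN+\dim\Gamma$. Only $q=k$ can contribute, and only through the fundamental classes of the components. These are translates, under $\mu_m^{2k}$, of graphs of permutations.

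So $Q$ is a linear combination of permutations plus terms $R_l\circ\res^{(l)}$. Precomposing with $a_k$ gives \eqref{eq:Q} with some scalar in place of $c$. Evaluating on $\wedge^kV_g$, which every $\res^{(l)}$ kills, shows that this scalar is $c$.
\end{proof}

\subsection{A special fibre}
Let $g_0\in\Gamma$ be general among the forms which vanish at $o$ and whose linear term at $o$ is an equation of $Y$. By Bertini's theorem, $D_{g_0}=X+X'$, where $X'$ is smooth, transversal to $D_f$, and meets $X$ transversally along $Y$.

Pull back $\cW$ along $\tau\mapsto g_0+\tau^mf$. Here $\tau$ runs over a $\mu_m$-stable Zariski neighborhood $\Delta$ of $0$ in the affine line, small enough that $\Delta\smallsetminus\{0\}$ maps to $\Gamma^\circ$. The resulting family is smooth over $\Delta$ except along $Y\times\{z=\tau=0\}$. There it is, \'etale locally, the product of $Y$ with
$$uv=\prod_{l=1}^m(z-\zeta^l\tau)\,,$$
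where $u$ and $v$ are equations of $X$ and $X'$.

Blow up the globally defined ideals $I_j:=(u,\prod_{l\leq j}(z-\zeta^l\tau))$, for $1\leq j\leq m-1$. This is the classical simultaneous resolution of the $A_{m-1}$ singularity \cite{Brieskorn}. We obtain a smooth projective family $\widetilde\cW\to\Delta$, unchanged over $\tau\neq0$. Its central fibre $W_0$ resolves $W_{g_0}$. The exceptional divisors $E_1,\ldots,E_{m-1}$ of $W_0$ are $\bbP^1$-bundles over $Y$, and $I_l\cO_{\widetilde\cW}$ has degree $\delta_{lj}$ on the fibres of $E_j$.

The automorphism $\theta\colon(z,\tau)\mapsto(\zeta z,\zeta\tau)$ preserves each $I_j$. It therefore acts on $\widetilde\cW$, and induces an automorphism $\theta_0$ of $W_0$ over $P$ which preserves each $E_j$.

The automorphism $\sigma$ is only birational on $\widetilde\cW$. Let $s$ be the specialization of $\sigma^\ast$ to $\fh(W_0)$. Then $s^m=\id$, and the specialization $\fm_0$ of $\fm$ is the summand on which $s=\zeta$.

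For $\tau\neq0$, the preimage of $X$ is the union of the $X\times\{z=\zeta^l\tau\}$. So $\res$ specializes to $m$ morphisms $r_l\colon\fh(W_0)\to\fh(X)$, which precomposition with $s$ permutes cyclically.

\begin{lemma}\label{lem:special}
We have $\fm_0=\fa\oplus\fb$, where $\fa\simeq\fh(Y)(-1)$ and $\theta_0^\ast$ acts by $1$ on $\fa$ and by $\zeta$ on $\fb$. Moreover, $r_l|_\fa=c_l\,i_\ast$ for scalars $c_l$ which are not all zero.
\end{lemma}
\begin{proof}
Let $\iota=(\iota_j)\colon\fh(Y)(-1)^{\oplus(m-1)}\to\fh(W_0)$ be given by the $E_j$, and let $\iota^t$ be its transpose. The entries of $\iota^t\iota$ are supported on the diagonal of $Y$, so they are scalars. They form the negative of the Cartan matrix of type $A_{m-1}$, which is invertible. Thus $\fh(W_0)=\im(\iota)\oplus\ker(\iota^t)$. We have $\theta_0^\ast\iota=\iota$ and $\iota^t\theta_0^\ast=\iota^t$.

The automorphism $\sigma$ is regular before the blow-up. Hence $s-\theta_0^\ast$ is supported on the union of the $E_j\times_YE_l$, which are irreducible of dimension $N$. So $s=\theta_0^\ast+\iota A\iota^t$ for a rational matrix $A$. Consequently, $s$ agrees with $\theta_0^\ast$ on $\ker(\iota^t)$, and acts on $\im(\iota)$ through a rational matrix $S$ of size $m-1$ with $S^m=1$.

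The correspondences $r_l$ and $\iota_j$ are supported on fibre products over $P$. Hence $r_l\iota_j$ is a cycle of dimension $n-1$ supported on the graph of $i$, and $r_l\iota_j=c_{lj}\,i_\ast$. The scalar $c_{lj}$ is the degree, on a fibre of $E_j$, of the closure $T_l\subset\widetilde\cW$ of $X\times\{z=\zeta^l\tau,\ \tau\neq0\}$. Since $I_l\cO_{\widetilde\cW}=\cO(-T_1-\cdots-T_l)$, the matrix $(c_{lj})$ has rank $m-1\geq2$.

Right multiplication by $S$ permutes the rows of $(c_{lj})$ cyclically, so $S\neq1$. As $m$ is prime, the characteristic polynomial of $S$ is the $m^{\mathrm{th}}$ cyclotomic polynomial, and $\zeta$ is a simple eigenvalue. Take for $\fa$ and $\fb$ the $\zeta$-eigenspaces of $s$ in $\im(\iota)$ and in $\ker(\iota^t)$. The last assertion follows from the rank of $(c_{lj})$.
\end{proof}

\subsection{Specialization of the determinant cycle}
Let $\widetilde\Delta$ be the normalization of $\Delta$ in $(\Delta\smallsetminus\{0\})\times_{\Gamma^\circ}\widetilde\Gamma$. The group $\mu_m\times G$ acts on this smooth curve, and $G$ is transitive on the points over $0$. Fix such a point. It is fixed by $(\zeta,\gamma)$ for some $\gamma\in G$. This element lifts $\theta$ to $\widetilde\cW\times_\Delta\widetilde\Delta$, and the lift induces $\theta_0$ on the chosen fibre.

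Away from $\tau=0$, the lift is the composite of $\sigma$ with the action of $(\zeta,\gamma)$ on the base. The Chow class $\alpha$ is an eigenvector for both, with $\sigma$ acting on all $b$ outputs. Its specialization $\alpha_0$ therefore satisfies
\begin{equation}\label{eq:eigen}
(\theta_0^\ast)^{\otimes b}\circ\alpha_0=\kappa\,\alpha_0
\end{equation}
for some scalar $\kappa$.

Write $\fm_0^{\otimes b}=\bigoplus_{j=0}^b\fm_{(j)}$, where $\fm_{(j)}$ is the sum of the tensor products having exactly $j$ factors $\fa$. The operator $(\theta_0^\ast)^{\otimes b}$ acts on $\fm_{(j)}$ by $\zeta^{b-j}$, and these scalars are distinct because $b<m$. By \eqref{eq:eigen}, $\alpha_0$ factors, modulo rational equivalence, through a single $\fm_{(j)}$.

We read off $j$ in singular cohomology. Since $\widetilde\cW$ is smooth and projective over $\Delta$, the image of $\alpha_0$ is the line $\det V_0$, where $V_0\subset H^N_B(\fm_0)$ is the common kernel of the $r_l$. By \eqref{eq:eigen}, $V_0$ is stable under $\theta_0^\ast$. So $j=\dim(V_0\cap H^N_B(\fa))$. By Lemma \ref{lem:special}, this intersection is the kernel of $i_\ast\colon H_B^{n-1}(Y)\to H_B^{n+1}(X)$. Hence $j=\nu$.

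Let $\mathrm{pr}\colon\fm_0\to\fa$ be the projection. Since $k>\nu$, we have $(\mathrm{pr}^{\otimes k}\otimes\id)\circ\alpha_0=0$. Therefore the specialization $Q_0$ of $Q$ satisfies $\mathrm{pr}^{\otimes k}\circ Q_0=0$.

Now specialize \eqref{eq:Q}, restrict it to $\fa^{\otimes k}$, and compose with $\mathrm{pr}^{\otimes k}$. The signs in $a_k(W_0)$ and $a_k(Y)$ agree, because $N=\dim Y+2$. By Lemma \ref{lem:special}, we get
$$0=c\,a_k(Y)+\sum_lR'_l\circ i_\ast^{(l)}$$
for some correspondences $R'_l$. As $c\neq0$, Theorem \ref{thm:relation} follows.

\section{Proof of Theorem \ref{thm:finite}}
\subsection*{Item (i)}
The category $\DM$ is generated, as a thick subcategory, by Chow motives \cite{Voevodsky}, and its Schur-finite objects form a thick subcategory \cite{Guletskii,Mazza}. So it suffices to treat $\fh(X)$, which we do by induction on $n$, the case $n=0$ being clear.

Let $Y\subset X$ be a smooth very ample divisor. By induction, there is an integer $w$ such that $\fh(Y)$ is killed by the Schur functor of every partition containing the $w\times w$ square. Let $k$ be as in Proposition \ref{prop:degenerate}(ii). Put $q:=4kw$ and $t:=q^2$, and let $\lambda$ be the $q\times q$ square. Every subpartition of $\lambda$ of size at least $t/2k=2wq$ contains the $w\times w$ square.

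Arrange the factors of $\fh(X)^{\otimes kt}$ in $t$ rows and $k$ columns. Let $a\in\bbQ[\fS_{kt}]$ act as $a_k(X)$ on each row, and let $y$ act as the central idempotent of $\lambda$ on each column. By Proposition \ref{prop:degenerate}(ii), $a$ acts as a sum of terms of the following form: in each row, either one input factors through $i^\ast$, or one output factors through $i_\ast$.

In each term, at least $t/2k$ rows make the same choice of column and of side. Multiplication by $y$ on that side kills the term. Indeed, the restriction of $\lambda$ to the symmetric group of those rows involves only subpartitions of $\lambda$, and these kill $\fh(Y)$. Thus $yay$ acts by zero.

On the other hand, the row group and the column group intersect trivially, so $ay\neq0$ in $\bbQ[\fS_{kt}]$. Hence $yay=(ay)^\ast(ay)\neq0$, where $\ast$ is the anti-involution which inverts permutations. The annihilator of $\fh(X)^{\otimes kt}$ is therefore a nonzero two-sided ideal of $\bbQ[\fS_{kt}]$. This means that some Schur functor kills $\fh(X)$.

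\subsection*{Item (ii)}
Since $\omega(M)$ and $\gr_F^\ast\omega(M)$ have the same dimension, item (ii) follows from Theorem \ref{thm:main} and the next lemma.

\begin{lemma}\label{lem:points}
For every nonzero Chow motive $M$, there is a fibre functor $\omega$ with $\omega(M)\neq0$.
\end{lemma}
\begin{proof}
We work in the abelian category of $\bbZ/2$-graded $\bbQ$-linear presheaves on $\Chow$, with the convolution tensor product and the Koszul sign rule. The functor $\Hom({\bf 1},-)$ is exact and commutes with colimits. Let $A$ be a nonzero commutative algebra in this category, and let $E$ be a nonzero dualizable $A$-module.

Suppose that $\Sym_A^r(E)\neq0$ for all $r$. Put $A':=\Sym_A(E\oplus E^\vee)/(\delta-1)$, where $\delta$ is the coevaluation. The power $\delta^r$ is the coevaluation of $\Sym^r_A(E)$, so $\delta$ is not nilpotent. Since $\delta$ is homogeneous of positive degree, $\delta-1$ is not invertible. Hence $A'\neq0$. By construction, $A'$ is a direct summand of $E\otimes_AA'$.

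If instead all exterior powers of $E$ are nonzero, we apply this to the parity shift of $E$ and split off an odd line. One of the two cases occurs. Otherwise a tensor power of $E$ would vanish, and then so would the dualizable module $E$.

Start with $E=M'\otimes A$, for a Chow motive $M'$, and repeat the construction with the complementary summand. By item (i), the number of lines which can be split off is bounded. So $M'$ becomes free of finite rank over a nonzero $A$-algebra.

Do this first for $M'=M$ and $A={\bf 1}$, where the rank obtained is nonzero. Then do it for all motives, by transfinite induction; filtered colimits of nonzero algebras are nonzero. We obtain $A\neq0$ over which every motive is free. Taking the even and odd global sections of $-\otimes A$ gives a tensor functor to free modules of finite rank over a nonzero supercommutative $\bbQ$-algebra. Reducing modulo a maximal ideal gives $\omega$.
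\end{proof}

\subsection*{Item (iii)}
For a Lefschetz cohomology, $F^\bullet$ is the filtration by degree. So Theorem \ref{thm:main}(iii) applies to its own Betti numbers.

If $M=M_+\oplus M_-$ is Kimura-finite, then every fibre functor sends $M_+$ to an even space and $M_-$ to an odd space. Hence $\dim\omega(M)$ does not depend on $\omega$. For $M=\fh(X)$, this gives $\sum_je_j=0$. All $e_j=e_{2n-j}$ are nonnegative, so $e_{n-1}=0$.

Conversely, suppose that $e_{n-1}=0$ for every Lefschetz cohomology. Then all $e_j$ vanish, by Theorem \ref{thm:main}(iii). By weak Lefschetz and induction on $n$, a smooth very ample divisor $Y$ has Kimura-finite motive.

By Conjecture B, the projector $\varpi$ of $H_B^\ast(X)$ onto the degrees different from $n$ is induced by a composite
$$\fh(X)\stackrel{u}{\longrightarrow}\fh(Y)\oplus\fh(Y)(-1)\stackrel{v}{\longrightarrow}\fh(X)\,.$$
Indeed, $L=i_\ast i^\ast$ has an algebraic left inverse on each $H^j_B(X)$ with $j<n$, and an algebraic right inverse on each $H^j_B(X)$ with $j>n$.

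The endomorphism $(uv)^2(1-uv)$ is homologically trivial, hence nilpotent by Kimura's nilpotence theorem \cite[Prop.~7.5]{Kimura}. It follows that $vu(1-vu)$ is nilpotent too. So there is a polynomial in $vu$, without constant term, which is an idempotent lifting $\varpi$. This gives $\fh(X)=M\oplus M'$, where $M$ is a direct summand of $\fh(Y)\oplus\fh(Y)(-1)$ and $H^\ast_B(M')$ lies in degree $n$. In particular, $M$ is Kimura-finite.

Let $r:=\dim H_B^\ast(M')$. For every Lefschetz cohomology, $H^\ast(X)$ and $H^\ast(M)$ have the classical total dimensions. So $H^\ast(M')$ has dimension $r$ and superdimension $(-1)^nr$, and is therefore purely of parity $n$. By item (ii), $\wedge^{r+1}M'=0$ if $n$ is even, and $\Sym^{r+1}M'=0$ if $n$ is odd. Hence $\fh(X)$ is Kimura-finite.

\subsection*{Proof of Corollary \ref{cor:examples}}
(i) By Bertini's theorem, such a linear section is reached by a chain of smooth hyperplane sections. As we have just seen, if $\fh(X)$ is Kimura-finite then all $e_j$ vanish, and a smooth hyperplane section has Kimura-finite motive.

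(ii) Write the ample class as $L=\sum_lq_l\,\varphi_{l\ast}[\bbP^1]$, with $\varphi_l\colon\bbP^1\to X$ and $q_l\in\bbQ$. Multiplication by $L$ is then $\sum_lq_l\,\varphi_{l\ast}\varphi_l^\ast$, which kills $H^1(X)$. Hard Lefschetz gives $H^1(X)=0$ for every Lefschetz cohomology, including singular cohomology. So Theorem \ref{thm:finite}(iii) applies.

\end{document}
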